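\documentclass{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\g}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\bbS}{\mathbb S}
\newcommand{\mc}{\mathcal}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\newcommand{\bi}{\mathbf i}
\newcommand{\bp}{\mathbf p}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\bPi}{\mathbf\Pi}
\newcommand{\RS}{\mathrm{RS}}
\renewcommand{\Re}{\operatorname{Re}}
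\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\title{A Cheeger--M\"uller Theorem for Kinetic Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kinetic Brownian motion interpolates between the geodesic flow and the Brownian motion of a Riemannian manifold $\M$. We extend its generator to differential forms on the sphere bundle with values in a flat vector bundle. The graded determinant of this extension needs no regularization. We prove that the resulting torsion equals the Ray--Singer torsion of the sphere bundle, for every closed $\M$ and every positive strength of the noise. For unimodular bundles this is the Reidemeister torsion, which answers a question of Ren and Tao. The proof is based on Gaussian elimination in the de Rham complex and on surgery.
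\end{abstract}

\maketitle

\section{Introduction}
Kinetic Brownian motion describes a particle that travels at unit speed while its direction diffuses \cite{FLJ07,ABT15}. Let $(\M,g)$ be a closed Riemannian manifold of dimension $n\geq2$ with sphere bundle $\pi\colon S\M\to\M$. Write $X$ for the geodesic vector field and $\Delta_\bbS$ for the nonnegative Laplacian of the fibers. The process with noise strength $\g>0$ has the generator
\[
P_\g=-X+\frac\g2\Delta_\bbS .
\]
Both ends of this family are classical. As $\g\to\infty$, its rescaled spectrum approaches the Laplace spectrum of $\M$. Kolb, Weich and Wolf \cite{KWW19,KWW22} proved the first results of this kind, for surfaces of constant curvature, and Ren and Tao \cite{RT22} proved the convergence for all closed manifolds. As $\g\to0$ in negative curvature, the spectrum converges to the Pollicott--Ruelle resonances by a theorem of Drouot \cite{Dro17}.

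Each end is also tied to Reidemeister torsion. The determinants of the Laplacians on forms give the Ray--Singer torsion \cite{RS71}, which equals the Reidemeister torsion by the theorem of Cheeger and M\"uller \cite{Che79,Mul78,Mul93}. The resonances on forms are the zeros and poles of the Ruelle zeta function. Its value at zero gives the torsion on hyperbolic manifolds \cite{Fri86}, and Fried conjectured the same in variable curvature \cite{Fri95}. We refer to \cite{She18,DGRS20,CD24,BS} for positive results, and to \cite{BL26} for examples showing that resonances at zero require a correction factor. With this background Ren and Tao asked how $P_\g$ is related to the Reidemeister torsion \cite[Section 1]{RT22}. We answer their question by an identity that holds for every $\g>0$ and in any curvature.

As at the two ends, the operator has to be extended to forms. Let $F\to\M$ be a flat complex vector bundle and $(\Omega,d)$ the de Rham complex of $S\M$ with values in $\pi^*F$. Let $\theta$ be the contact form and $\delta_\bbS$ the codifferential of the fibers. We set
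\[
W^k=\Omega^k\cap\ker\iota_X,\qquad J=1-\theta\wedge\iota_X,\qquad G=J\Big(-\iota_X+\frac\g2\delta_\bbS\Big).
\]
Thus $J$ projects $\Omega^k$ onto $W^k$, and $G$ maps $\Omega^k$ to $W^{k-1}$. For each $a\in W^k$ there is a unique form $ja\in\Omega^k$ with $Jja=a$ and $Gja=0$. We define
\begin{equation}\label{eq:Q}
Q_\g^k=G\,d\,j\colon W^k\to W^k,\qquad 0\leq k\leq 2n-2.
\end{equation}
This is the sum of the Lie derivative $-\mc L_X$ and an elliptic second order operator along the fibers, and $Q^0_\g=P_\g$ (Lemma~\ref{la:structure}). Its determinant can be defined by a convergent integral.

\begin{theorem}\label{thm:det}
For $\g,t>0$ the operator $e^{-tQ^k_\g}$ has a smooth kernel, and $\Tr e^{-tQ_\g^k}=\mc O(t^\infty)$ as $t\to0$. The function
\[
D^k_\g(\lambda)=\exp\Big(-\int_0^\infty e^{-\lambda t}\Tr e^{-tQ^k_\g}\,\frac{dt}t\Big),\qquad\Re\lambda\gg1,
\]
extends to an entire function. Its zeros are the eigenvalues of $-Q^k_\g$, with their algebraic multiplicities.
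\end{theorem}

We call $Z_\g=\prod_k(D_\g^k)^{(-1)^k}$ the \emph{kinetic zeta function}. At $\g=0$ we have $Q_0=-\mc L_X$. On an orientable manifold of negative curvature the same formula, read with flat traces, then gives the Ruelle zeta function to the power $(-1)^{n-1}$ \cite{DZ16}.

Let $Z^*_\g(0)$ be the leading Laurent coefficient of $Z_\g$ at zero, and let $\mc V^k$ be the generalized kernel of $Q^k_\g$. The spaces $\mc C^k=\mc V^k\oplus\mc V^{k-1}$ form a finite dimensional complex with cohomology $H^\bullet(S\M,\pi^*F)$. For each basis $\bh$ of the cohomology this complex has a canonical torsion $\tau(\mc C,\bh)$, see Section~\ref{sec:gauss}. We define the \emph{kinetic torsion} by
\[
T_\g(\bh)=|Z^*_\g(0)|\,\tau(\mc C,\bh).
\]
If $Q_\g$ is invertible, this is simply $|Z_\g(0)|$. The second factor plays the role of the finite dimensional factors in \cite{BL08,CD24,BS}. Our main result is the following.

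\begin{theorem}\label{thm:main}
Let $(\M,g)$ be a closed Riemannian manifold of dimension $n\geq2$, let $F$ be a flat complex vector bundle on $\M$, and let $\bh$ be a basis of $H^\bullet(S\M,\pi^*F)$. For every $\g>0$ the kinetic torsion equals the Ray--Singer torsion of the sphere bundle:
\[
T_\g(\bh)=T_\RS(S\M,\pi^*F,\bh).
\]
In particular, if $F$ is unimodular, then $T_\g(\bh)$ is the Reidemeister torsion $\tau(S\M,\pi^*F,\bh)$.
\end{theorem}

Here unimodular means that all holonomies have determinant of modulus one. Thus the formula conjectured by Fried for the geodesic flow holds exactly once any positive amount of noise is added.

\begin{corollary}\label{cor:main}
Let $(\M,g)$ be closed and orientable, and let $\g>0$.
\begin{enumerate}[(i)]
\item If $F$ is unimodular and acyclic, then $T_\g=\tau(\M,F)^2$ for odd $n$ and $T_\g=1$ for even $n$. In particular, for odd $n$ we have $|Z_\g(0)|=\tau(\M,F)^2$ whenever $Q_\g$ is invertible.
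\item If $F=\C$ and $\bh$ is a basis of the integral cohomology modulo torsion, then
\[T_\g(\bh)=\prod_k|H^k(S\M,\Z)_{\mathrm{tors}}|^{(-1)^{k+1}}.\]
On a connected surface of genus at least two this number is $|\chi(\M)|^{-1}$.
\end{enumerate}
\end{corollary}

We do not study the singular limit $\g\to0$, so we make no claim about the Ruelle zeta function itself. Nor do we determine in general for which $\g$ the operator $Q_\g$ is invertible (see Remark~\ref{rem:flat} for examples). Theorem~\ref{thm:main} does not need this information.

The closest earlier result concerns the hypoelliptic Laplacian of Bismut \cite{Bis05} on $T^*\M$, whose torsion was compared with the Ray--Singer torsion by Bismut and Lebeau \cite{BL08}. That operator is the anticommutator of $d$ with a second differential. The same recipe does not apply to $-\iota_X+\frac\g2\delta_\bbS$ on the sphere bundle, since its square is not zero. There is also the torsion of the Rumin complex of a contact manifold \cite{RS12}, which agrees with the Ray--Singer torsion up to local terms \cite{AQ22}. Its Laplacians are self-adjoint and diffuse in all contact directions.

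The proof starts from the observation that $Q_\g$ is a matrix block of $d$. The torsion of a finite complex is the alternating product of the determinants of such blocks \cite[Section 2]{Tur01}. In the language of field theory, $Gw=0$ is a gauge condition. For $\g=0$ it is the contact gauge of Hadfield, Kandel and Schiavina \cite{HKS20}, who interpreted Fried's conjecture as independence of the gauge. The difficulty is to exclude anomalies in infinite dimensions, and we do this in three steps.

First, a particle of unit speed is very unlikely to return in a short time. This implies that $T_\g$ is independent of $\g$ and of the metric. Second, we deform $Q_\g$ to an elliptic operator of order one. We do not compute the anomaly of this singular deformation, but we show that it cancels between manifolds made of the same local pieces. Third, surgery shows that $\log(T_\g/T_\RS)$ is a multiple of the Euler characteristic, an idea that goes back to \cite{Che79,Mul78}. A parity argument on the round sphere shows that the multiple is zero.

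Section~\ref{sec:prelim} contains the basic properties of $Q_\g$ and the linear algebra. In Section~\ref{sec:inv} we prove Theorem~\ref{thm:det} and the invariance of $T_\g$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:comp}. The hypoelliptic estimates and the computation on the sphere are in the appendices.

\section{Preliminaries}\label{sec:prelim}
We give $S\M$ the Sasaki metric and $F$ a Hermitian metric $h^F$. All bundles carry the metric connections $\nabla$ induced by the Levi-Civita connection and the unitary part of the flat connection. We write $\Lambda=(1+\nabla^*\nabla)^{1/2}$ and $\|f\|_s=\|\Lambda^sf\|$, and $\Psi^m$ denotes the pseudodifferential operators of order $m$. On graded spaces $\Str=\sum_k(-1)^k\Tr_k$ and $\sdet=\prod_k\det_k^{(-1)^k}$. The bracket of two operators of odd degree is their anticommutator. Throughout, $\ve=\g/2$.

\subsection{Kinetic Brownian Motion on Forms}
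The splitting of $TS\M$ into its horizontal part, which contains $X$, and its vertical part gives each form a horizontal and a vertical degree. The forms $\theta$ and $d\theta$ have bidegrees $(1,0)$ and $(1,1)$. We have $d=d_\bbS+d_H+d_R$ with bidegrees $(0,1)$, $(1,0)$ and $(2,-1)$. Here $d_R$ is a bundle map given by the curvature, and $d_\bbS$ is the exterior derivative on $S_x\M$ of forms with values in the fixed space $\bigwedge T_x^*\M\otimes F_x$. The operator $\delta_\bbS$ is the adjoint of $d_\bbS$. It does not depend on $h^F$.

We call a differential operator \emph{vertical} if it differentiates only along the fibers. We write $\xi_H$ and $\xi_V$ for the horizontal and vertical parts of a covector.

The anticommutators $[\delta_\bbS,\theta\wedge]$ and $[\delta_\bbS,\iota_X]$ have order zero, and the first one raises the horizontal degree. Hence $m=1-\ve J[\delta_\bbS,\theta\wedge]$ is a unipotent bundle automorphism of $W$, and $G(\theta\wedge b)=-mb$ for $b\in W$. It follows that
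\[
\Phi=(J,G)\colon\Omega^k\to\bW^k\coloneqq W^k\oplus W^{k-1}
\]
is invertible. Its inverse is the differential operator
\begin{equation}\label{eq:inverse}
\Phi^{-1}(a,b)=ja+j'b,\qquad j'b=-\theta\wedge m^{-1}b,\qquad ja=a+\ve\,\theta\wedge m^{-1}J\delta_\bbS a.
\end{equation}

\begin{lemma}\label{la:structure}
We have $Q_\g=-\mc L_X+\ve A$, where $A$ is a vertical operator of order two that depends polynomially on $\ve$. Its principal symbol is $|\xi_V|^2+\ve\nu(\xi_V)$, where $\nu$ strictly raises the horizontal degree. Moreover $Q^0_\g=P_\g$.
\end{lemma}
\begin{proof}
Put $\delta=-\iota_X+\ve\delta_\bbS$. Since $J\delta j=0$, we have $\delta ja=\theta\wedge c$ with $c=\ve\iota_X\delta_\bbS ja$. Thus $Jd\delta ja=d\theta\wedge c$. As $\mc L_X$ commutes with $J$, we obtain
\[
Q_\g=J[d,\delta]j-Jd\delta j=-\mc L_X+\ve J[d,\delta_\bbS]j-\ve\,d\theta\wedge\iota_X\delta_\bbS j .
\]
Parallel transport acts on the fibers by isometries, so $[d_H,\delta_\bbS]=0$. Therefore $[d,\delta_\bbS]$ is vertical with principal symbol $|\xi_V|^2$, and it does not lower the horizontal degree.

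Now insert \eqref{eq:inverse}. The summand $a$ of $ja$ contributes the symbol $|\xi_V|^2$ to $A$, because $\iota_X\delta_\bbS a=[\iota_X,\delta_\bbS]a$ has order zero. The other summand contributes
\[
\ve\big(J[d,\delta_\bbS]\,\theta\wedge{}-d\theta\wedge\iota_X\delta_\bbS\,\theta\wedge{}\big)m^{-1}J\delta_\bbS .
\]
The operator in parentheses has order one, since $J\theta\wedge{}=0$, and it strictly raises the horizontal degree. In degree zero $j=1$ and $Gd=-X+\ve\Delta_\bbS$.
\end{proof}

\subsection{Hypoelliptic Estimates}
We need estimates for a slightly larger class of operators. Choose vertical vector fields $V_l$ with $\sum\xi(V_l)^2=|\xi_V|^2$. Choose also vector fields $X_l$ in $\ker\theta$ with $\sum\xi(X_l)^2=|\xi'|^2$, where $\xi'=\xi-\xi(X)\theta$.

\begin{definition}
An operator on $W^k$ is of \emph{kinetic type} if, for some bundle metric,
\begin{equation}\label{eq:type}
Q=-\nabla_X+\sum_{i,l}Y_i^*a_{il}Y_l+\sum_iB_iY_i+B_0 .
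\end{equation}
Here the list $(Y_i)$ consists of the operators $\sqrt\ve\,\nabla_{V_l}$ and $\sqrt u\,\Lambda^{-1/2}\nabla_{X_l}$, with constants $\ve,u\geq0$ and $\ve+u>0$. The $B_i$ and $B_0$ lie in $\Psi^0$, and the $a_{il}$ are bundle maps with $\Re\sum\langle a_{il}f_l,f_i\rangle\geq\frac12\sum|f_i|^2$.
\end{definition}

By Lemma~\ref{la:structure}, $Q_\g$ is of kinetic type with $u=0$. For small $\ve$ the given metric will do. In general we rescale the metric by a constant in each horizontal degree so that $\ve\nu$ becomes small.

\begin{proposition}\label{prop:hypo}
Let $Q$ be of kinetic type and $\sigma=1/8$. For each $s\in\R$ there are $\lambda_s,C_s>0$ such that $Q+z$ is invertible on $H^s$ for real $z\geq\lambda_s$, and
\begin{equation}\label{eq:hypo}
\Re z\,\|f\|_s+\|f\|_{s+\sigma}+\sum\|Y_if\|_{s+\sigma/2}\leq C_s\|(Q+z)f\|_s .
\end{equation}
The spectrum of $Q$ is discrete, and its spectral projectors are smoothing and of finite rank.

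If $u=0$, then \eqref{eq:hypo} holds for $\Re z\geq\lambda_s$, and $e^{-tQ}$ is a strongly continuous semigroup on each $H^s$. For $0<t\leq1$ its norm $H^{-s}\to H^s$ is bounded by a constant times a power of $1/t$.

All constants are uniform if the metrics vary in a compact family, the data in \eqref{eq:type} are bounded, and $\ve+u$ is bounded below.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:hypo}.
\end{proof}

In a smooth family of kinetic type the resolvents are bounded $H^s\to H^{s+\sigma}$, and Lipschitz in the parameter as maps $H^s\to H^{s-2}$. By interpolation they are norm continuous on $H^s$. Hence spectral projectors and semigroups can be differentiated by means of the resolvent identity and Duhamel's formula. A dot denotes such a derivative.

\subsection{Torsion}
Let $(\mc C,\partial)$ be a finite dimensional complex with bases $c^k$, and let $\bh=(\bh^k)$ be a basis of its cohomology. Choose $b^k\subset\mc C^k$ such that $\partial b^k$ is a basis of $\partial\mc C^k$. The torsion is
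\[
\tau(\mc C,\bh)=\prod_k\big|\det\big(\partial b^{k-1},\bh^k,b^k\,/\,c^k\big)\big|^{(-1)^{k+1}} .
\]
An isomorphism $A\colon\mc C^k\to\mc C^{k+1}$ has torsion $|\det A|^{(-1)^k}$. If $f\colon\mc C\to\mc C'$ is an isomorphism of complexes, then
\begin{equation}\label{eq:iso}
\tau(\mc C',f\bh)=|\sdet f|^{-1}\,\tau(\mc C,\bh).
\end{equation}
The Reidemeister torsion is the torsion of the cellular cochain complex. If the $c^k$ are orthonormal and $\Delta=(\partial+\partial^*)^2$, then
\begin{equation}\label{eq:RS}
\log\tau(\mc C,\bh)=\sum_k(-1)^{k+1}\Big(\frac k2\log{\det}'\Delta^k+\log\vol\bh^k\Big).
\end{equation}
Here $\det'$ omits the eigenvalue zero, and $\vol\bh^k$ is the square root of the Gram determinant of the harmonic representatives.

The right side of \eqref{eq:RS}, for the Hodge Laplacian on $\Omega$ and with zeta regularized determinants, defines $\log T_\RS(S\M,\pi^*F,\bh)$. We use two known facts. Since $S\M$ has odd dimension, $T_\RS$ is independent of the metrics on $S\M$ and $\pi^*F$ \cite[Theorem 0.1]{BZ92}. For unimodular $F$ it equals the Reidemeister torsion \cite{Mul93}.

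\subsection{Gaussian Elimination}\label{sec:gauss}
Let $\Phi\colon\Omega\to\bW$ be any degree preserving pseudodifferential operator with a pseudodifferential inverse. We write
\[
\bd=\Phi\,d\,\Phi^{-1}=\begin{pmatrix}d_{11}&d_{12}\\Q&d_{22}\end{pmatrix}
\]
and assume that $Q$ is of kinetic type. For $\Phi=(J,G)$ this block is $Q_\g$. From $\bd^2=0$ we get
\begin{equation}\label{eq:intertwine}
Qd_{11}+d_{22}Q=0 .
\end{equation}
For a degree preserving operator $B$ on $W$ put $\kappa_B(a,b)=(Bb,0)$. This has degree $-1$ on $\bW$, and
\begin{equation}\label{eq:homotopy}
[\bd,\kappa_B]=\begin{pmatrix}BQ&d_{11}B+Bd_{22}\\0&QB\end{pmatrix}.
\end{equation}

A \emph{cut} is the spectral projector $\Pi$ of $Q$ for a finite set of complex numbers containing $0$. Let $S$ be the inverse of $Q$ on $\ker\Pi$, extended by zero on $\mc V=\Pi W$. Put $\kappa=\kappa_S$ and $\bPi=\Pi\oplus\Pi$. Then
\[
\bW=\bW_1\oplus\mc C\oplus\bW_2,\qquad \bW_1=\ker\Pi\oplus0,\quad\mc C=\bPi\bW,\quad\bW_2=0\oplus\ker\Pi .
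\]
We define
\[
\bi=(1-\kappa\bd)\bPi,\qquad\bp=\bPi(1-\bd\kappa),\qquad\partial=\bp\,\bd\,\bi=\bPi(\bd-\bd\kappa\bd)\bPi .
\]
We have $\kappa^2=\kappa\bPi=\bPi\kappa=0$ and $\kappa\bd\kappa=\kappa$. The operator $1-\kappa\bd$ vanishes on $\bW_1$, and $1-\bd\kappa$ takes values in $\bW_1\oplus\mc C$. Hence
\begin{equation}\label{eq:ip}
\bp\bi=\bPi,\qquad\bi\bp=(1-\kappa\bd)(1-\bd\kappa)=1-[\bd,\kappa].
\end{equation}
So $(\mc C,\partial)$ is a complex, and $\bi,\bp$ are mutually inverse homotopy equivalences. We identify the cohomologies of $\Omega$ and $\mc C$ by $\bp\Phi$. To define $\tau(\mc C,\bh)$, choose a basis of each $\mc V^k$ and use it in both $\mc C^k$ and $\mc C^{k+1}$. The choice cancels.

Let $1+\bN$ be the operator that equals $1$ on $\bW_1$, $\bi$ on $\mc C$, and $\bd\kappa$ on $\bW_2$. Then $\bN$ is strictly triangular with respect to the decomposition above. Checking on each summand gives
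\begin{equation}\label{eq:diag}
(1+\bN)^{-1}\bd\,(1+\bN)=\partial\oplus(Q\colon\bW_1\to\bW_2).
\end{equation}

Suppose that $\Pi'$ is a larger cut. The differential of $\mc C'$ has lower left block $Q|_{\mc V'}$, and eliminating in $\mc C'$ with the cut $\Pi$ gives $\mc C$. By \eqref{eq:iso} and \eqref{eq:diag}, applied to $\mc C'$,
\begin{equation}\label{eq:cut}
\tau(\mc C',\bh)=\big|\sdet Q|_{\mc V'/\mc V}\big|\,\tau(\mc C,\bh).
\end{equation}

\begin{lemma}\label{la:var}
Let $\Phi$ and the cut $\Pi$ depend smoothly on a parameter $u$, and put $\Gamma=\dot\Phi\Phi^{-1}$. Then
\begin{align}
\frac d{du}\log\tau(\mc C,\bh)&=-\Re\Str(\Gamma\bi\bp),\label{eq:var1}\\
\Str(B\dot Q)&=-\Str(\Gamma[\bd,\kappa_B]).\label{eq:var2}
\end{align}
The second identity holds for smoothing $B$. It also holds for any trace on an algebra containing all the operators involved.
\end{lemma}
\begin{proof}
We have $\dot\bd=\Gamma\bd-\bd\Gamma$ and $\Str(B\dot Q)=\Str(\kappa_B\dot\bd)$. Since $\kappa_B$ and $\bd$ are odd, cyclicity gives \eqref{eq:var2}.

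For \eqref{eq:var1} suppose first that $\Pi$ is constant. The map $f_u=\bp_u\Phi_u\Phi_{u_0}^{-1}\bi_{u_0}$ is a chain map $(\mc C,\partial_{u_0})\to(\mc C,\partial_u)$ that preserves $\bh$, and $f_{u_0}=1$. At $u_0$ we have $\dot f=\bp\Gamma\bi+\dot\bp\bi$. The last term vanishes, because $\dot\bp=-\bPi(\dot\bd\kappa+\bd\dot\kappa)$ and both $\kappa$ and $\dot\kappa$ vanish on $\bW_1\oplus\mc C$. Now use \eqref{eq:iso}.

In general there is locally a smooth invertible family $U$ such that $U-1$ is smoothing and $U^{-1}\Pi U$ is constant \cite[Ch.~II \S4.2]{Kat76}. Replacing $\Phi$ by $(U^{-1}\oplus U^{-1})\Phi$ does not change $\tau(\mc C,\bh)$. We obtain \eqref{eq:var1} with $\Gamma-K\oplus K$ in place of $\Gamma$, where $K=\dot UU^{-1}$. Both diagonal blocks of $\bi\bp$ equal $\Pi$, and each $W^k$ occurs in two consecutive degrees of $\bW$. So $K\oplus K$ contributes zero.
\end{proof}

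\section{Invariance of the Kinetic Torsion}\label{sec:inv}
In this section $Q=Q_\g$. All estimates are uniform when $\g>0$ and $g$ vary in a compact smooth family. We begin with the fact that the process does not return in a short time. The proof uses exponential weights as in \cite{Dav87}.

\begin{lemma}\label{la:return}
Let $B$ be a differential operator and $0\leq s\leq t\leq 1$. The kernel of $e^{-(t-s)Q}Be^{-sQ}$ and all its derivatives are $\mc O(t^\infty)$ on the set $\{(y,y')\mid\dist(\pi y,\pi y')\leq t/8\}$, uniformly in $s$.
\end{lemma}
\begin{proof}
Let $\psi$ be a smooth real function. Conjugation by $e^\psi$ replaces $-\nabla_X$ by $-\nabla_X+X\psi$ and $\nabla_{V_l}$ by $\nabla_{V_l}-V_l\psi$. By \eqref{eq:type} and the Cauchy--Schwarz inequality, $f_s=e^{-sQ}f$ satisfies
\begin{equation}\label{eq:weight}
\frac12\frac d{ds}\|e^\psi f_s\|^2\leq-\int\Big(X\psi-C\sum|V_l\psi|^2-C\Big)|e^\psi f_s|^2 ,
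\end{equation}
with $C$ independent of $\psi$. First take $\psi=R\,\phi\circ\pi$ with $|d\phi|\leq1$ and let $R\to\infty$. This shows that the projection of the support of $f_s$ to $\M$ spreads with speed at most one.

Next fix $x_0\in\M$ and a small $t$. Put $\rho=\dist(x_0,\pi(\cdot))$ and $\psi=ct^{-2}X(\rho^2/2)$ near $\{\rho\leq2t\}$. On this set
\[
X\psi\geq\tfrac34ct^{-2},\qquad\sum|V_l\psi|^2\leq4c^2t^{-2},\qquad|\psi|\leq ct^{-2}\rho .
\]
Fix $c>0$ small. As long as $f_s$ is supported in $\{\rho\leq2t\}$, \eqref{eq:weight} gives
\begin{equation}\label{eq:decay}
\|e^{a\psi}f_s\|\leq e^{-2acs/(3t^2)}\|e^{a\psi}f\|,\qquad a=1,2 .
\end{equation}
Let $f$ be supported in $\{\rho\leq t/4\}$ and let $B$ have order $l$. Then
\[
\|e^\psi Bf_s\|^2=\langle B^*e^{2\psi}Bf_s,f_s\rangle\leq Ct^{-2l}\|f\|_{2l}\,\|e^{2\psi}f_s\| .
\]
We apply \eqref{eq:decay} with $a=2$ for the time $s$, and then with $a=1$ for the time $t-s$. All supports remain in $\{\rho\leq2t\}$, and $|\psi|\leq c/(4t)$ on $\{\rho\leq t/4\}$. Hence
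\[
\|e^{-(t-s)Q}Be^{-sQ}f\|_{L^2(\rho\leq t/4)}\leq Ct^{-l}e^{-2c/(3t)+c/(2t)}\|f\|_{2l}=Ct^{-l}e^{-c/(6t)}\|f\|_{2l}.
\]
So the kernel, cut off smoothly to $\{\rho\leq t/4\}$ in both variables, is exponentially small in a negative Sobolev norm. One of the times $s$ and $t-s$ is at least $t/2$. By Proposition~\ref{prop:hypo} every Sobolev norm of the kernel is therefore bounded by a power of $1/t$. The claim follows by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The first assertions follow from Proposition~\ref{prop:hypo} and Lemma~\ref{la:return}. Let $a_j$ be the eigenvalues of $Q^k$. By Lidskii's theorem, $\Tr e^{-tQ^k}=\sum e^{-ta_j}$ with absolute convergence. With Euler's constant $c_E$, the function
\begin{equation}\label{eq:E}
E(z)=\exp\Big(-\int_1^\infty e^{-sz}\frac{ds}s\Big)=z\exp\Big(c_E-\int_0^1(1-e^{-sz})\frac{ds}s\Big)
\end{equation}
extends from $\Re z>0$ to an entire function. Its only zero is a simple zero at the origin, and $E(z)=1+\mc O(e^{-\Re z})$ for $\Re z\geq1$. For any $t>0$ the continuation is now given by
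\begin{equation}\label{eq:product}
D^k_\g(\lambda)=\exp\Big(-\int_0^te^{-\lambda s}\Tr e^{-sQ^k}\frac{ds}s\Big)\prod_jE\big(t(a_j+\lambda)\big).
\end{equation}
\end{proof}

By \eqref{eq:cut}, the kinetic torsion can be computed from any cut:
\begin{equation}\label{eq:anycut}
T_\g(\bh)=\tau(\mc C,\bh)\lim_{\lambda\to0}\left|\frac{Z_\g(\lambda)}{\sdet(Q|_{\mc V}+\lambda)}\right| .
\end{equation}

\begin{proposition}\label{prop:inv}
$T_\g(\bh)$ is independent of $\g>0$ and of the metrics $g$ and $h^F$.
\end{proposition}
\begin{proof}
The metric $h^F$ does not enter the definition. Let $\g$ and $g$ depend smoothly on a parameter $u$. We identify the sphere bundles by radial projection, which fixes $(\Omega,d)$, and we identify the spaces $W$ by a smooth family of bundle isomorphisms. Then $\Gamma=\dot\Phi\Phi^{-1}$ is a differential operator.

The operators $e^{-Q}$ are compact and depend continuously on $u$. On a short interval $[u_0,u_1]$ we can therefore take as cut the projector for $\{\Re z<a\}$, with a suitable fixed $a>0$. By \eqref{eq:E}--\eqref{eq:anycut},
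\[
\log T_\g=\log\tau(\mc C,\bh)-\Re\int_t^\infty\Str\big(e^{-sQ}(1-\Pi)\big)\frac{ds}s+(c_E+\log t)\Str\Pi+\mc O(t).
\]
The third term does not depend on $u$. Since $\dot\Pi$ is off-diagonal with respect to $\Pi$, the derivative of the second term is $\Re\Str(Se^{-tQ}\dot Q)$. Put $k_t=\int_0^te^{-sQ}ds$, so that $S-Se^{-tQ}=k_t-k_t\Pi$. The operator $k_t\Pi$ is $\mc O(t)$ in the topology of smooth kernels. Lemma~\ref{la:var} and \eqref{eq:ip} now give
\begin{equation}\label{eq:anomaly}
\log T_\g\Big|_{u_0}^{u_1}=-\Re\int_{u_0}^{u_1}\Str\big(\Gamma(1-[\bd,\kappa_{k_t}])\big)\,du+\mc O(t).
\end{equation}
By \eqref{eq:homotopy},
\[
1-[\bd,\kappa_{k_t}]=\begin{pmatrix}e^{-tQ}&-A_t\\0&e^{-tQ}\end{pmatrix},\qquad A_t=d_{11}k_t+k_td_{22}.
\]
We have $A_0=0$, and \eqref{eq:intertwine} gives $(\partial_t+Q)A_t=(d_{11}+d_{22})e^{-tQ}$. Therefore
\[
A_t=\int_0^te^{-(t-s)Q}(d_{11}+d_{22})e^{-sQ}\,ds .
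\]
By Lemma~\ref{la:return} the integrand in \eqref{eq:anomaly} is $\mc O(t^\infty)$. Letting $t\to0$ finishes the proof.
\end{proof}

\section{Comparison with the Ray--Singer Torsion}\label{sec:comp}
Both torsions change by the same factor when $\bh$ is changed. By Proposition~\ref{prop:inv}, the number
\[
c(\M,F)=\log T_\g(\bh)-\log T_\RS(S\M,\pi^*F,\bh)
\]
therefore depends only on the smooth manifold $\M$ and the flat bundle $F$. It is additive under disjoint unions. We have to show that it vanishes.

A \emph{local isomorphism} is an isometry $\varphi\colon U\to U'$ between open subsets of $\M$, together with a lift to $F$ that preserves the flat connection and $h^F$. It acts on $S\M$ and on all our bundles. A locally constant function $w\colon\M\to\R$ is \emph{balanced} if
\begin{equation}\label{eq:balanced}
w=\sum_l\big(\chi_l-\chi_l\circ\varphi_l^{-1}\big)
\end{equation}
for finitely many local isomorphisms $\varphi_l\colon U_l\to U_l'$ and real functions $\chi_l\in C_c^\infty(U_l)$. We write $w_\alpha$ for the value of $w$ on the component $\M_\alpha$. The main step is the following.

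\begin{proposition}\label{prop:balanced}
If $w$ is balanced, then $\sum_\alpha w_\alpha\,c(\M_\alpha,F)=0$.
\end{proposition}

We fix a representation \eqref{eq:balanced} until the end of its proof.

\subsection{A Relative Trace}
Let $\mc A$ be the set of operators $A$ between our bundles with the following properties. They preserve the components, and they map $H^s\to H^{s-r}$ for some $r$ and all $s$. Their kernel is smooth off the diagonal. Finally, for each $l$ the operator $A-\varphi_l^*A\varphi_{l*}$ has a smooth kernel $K_{A,l}$ over $U_l\times U_l$. A family is \emph{bounded in $\mc A$} if $r$ is fixed, the operator norms are bounded, and all these smooth kernels are locally bounded in $C^\infty$.

Write $\chi\prec\chi'$ if $\chi'=1$ near the support of $\chi$. In this case $\chi AB\chi$ equals $(\chi A\chi')(\chi'B\chi)$ up to a smoothing operator. Hence $\mc A$ and its bounded families are closed under products, and clearly also under adjoints. The algebra $\mc A$ contains the smoothing operators that preserve the components, and all our differential operators. It also contains the powers of $\Lambda$, since their symbols are locally determined \cite{See67}. For $A\in\mc A$ acting on one bundle we define
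\[
\Tr_wA=\sum_l\int_{S\M}\chi_l(\pi y)\,\tr K_{A,l}(y,y)\,dy .
\]
This vanishes on operators that commute with the $\varphi_l$, such as the identity. We have $\Tr_wA^*=\overline{\Tr_wA}$. If $A$ is of trace class with a continuous kernel, then $\Tr_wA=\Tr(wA)$. By the Arzel\`a--Ascoli theorem, $\Tr_w$ is continuous along bounded families that converge strongly on $C^\infty$.

\begin{lemma}
We have $\Tr_w(AB)=\Tr_w(BA)$ for $A,B\in\mc A$.
\end{lemma}
\begin{proof}
Passing to a direct sum, we may assume that both operators act on one bundle. By locality of the heat kernel, $H_t=e^{-t\nabla^*\nabla}$ is bounded in $\mc A$ for $0<t\leq1$. It tends strongly to $1$. Since $w$ commutes with $\mc A$, cyclicity of the ordinary trace gives
\[
\Tr_w\big((AB-BA)H_t\big)=\Tr_w\big(A(BH_t-H_tB)\big).
\]
Now let $t\to0$.
\end{proof}

\subsection{Relative Determinants}
We attach a determinant to this trace, in the spirit of \cite{HS84}. Call $A\in\mc A\cap\Psi^2$ \emph{admissible} if the following holds for each $s$ and each $\chi\in C^\infty(S\M)$. For large $\lambda>0$ the resolvent $R_\lambda=(A+\lambda)^{-1}$ exists on $H^s$, and the operators
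\[
\lambda R_\lambda\colon H^s\to H^s,\qquad R_\lambda\colon H^s\to H^{s+\sigma},\qquad[A,\chi]R_\lambda\colon H^s\to H^{s+\sigma/2}
\]
are uniformly bounded. For families we require uniformity in the parameter.

Operators of kinetic type in $\mc A$ are admissible by \eqref{eq:hypo}, because $[Q,\chi]\in\sum\Psi^0Y_i+\Psi^0$. So are classical elliptic operators in $\mc A$ of order one or two whose principal symbol has no eigenvalue in $(-\infty,0]$, by Seeley's resolvent estimate \cite{See67}. An admissible operator has compact resolvent and smooth generalized eigenvectors, so its spectrum does not depend on $s$.

\begin{lemma}
If $A$ is admissible, then $\lambda R_\lambda$ is bounded in $\mc A$ for large $\lambda$. Moreover $R_z$ is locally bounded in $\mc A$ away from its poles.
\end{lemma}
\begin{proof}
The same argument proves both claims, and we write $R$ for the resolvent. For $r\geq2$ the iterated commutator $\ad_\chi^rA$ lies in $\Psi^{2-r}$. Hence $(\ad^r_\chi A)R$ gains $r\sigma/2$ derivatives for every $r\geq1$. Iterating $\ad_\chi R=-R(\ad_\chi A)R$, we see that $\lambda\ad_\chi^rR$ gains $r\sigma/2$ derivatives uniformly. If $\chi_1\prec\chi$ and $\chi\chi_2=0$, then $\chi_1R\chi_2=\chi_1(\ad^r_\chi R)\chi_2$ for all $r$. This bounds the kernel off the diagonal.

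Next take $\chi_1\prec\chi_2\prec\chi_3$ in $C_c^\infty(U_l)$ and put $I=\chi_3\varphi_l^*$. Then $\chi_2[I,A]$ is smoothing, and
\[
\lambda\chi_1[R,I]=\lambda\chi_1R\,\chi_2[I,A]R+\lambda\chi_1R(1-\chi_2)[I,A]R .
\]
Both terms are bounded families of smoothing operators. This bounds $K_{\lambda R,l}$.
\end{proof}

Since $R_\lambda=\lambda^{-1}(1-AR_\lambda)$ and $\Tr_w1=0$, we get $\Tr_wR_\lambda=\mc O(\lambda^{-2})$. For admissible and invertible $A$ we can thus define
\[
\ell(A)=-\Re\int_0^\infty\Tr_w(A+z)^{-1}\,dz .
\]
The path avoids the poles and eventually follows the positive real axis. The residues are real, so the choice of path does not matter. If $\Pi$ is a cut of $A$, we write $\widehat A=A(1-\Pi)+\Pi$.

\begin{lemma}\label{la:ell}
\begin{enumerate}[(i)]
\item In a smooth family of admissible invertible operators, $\frac d{du}\ell(A)=\Re\Tr_w(\dot AA^{-1})$.
\item Let $A$ be $Q_\g^k$ or the Hodge Laplacian $\Delta^k$, and let $\Pi$ be the projector onto its generalized kernel. Then $\ell(\widehat A)=\sum w_\alpha\log|{\det}'A_\alpha|$. Here ${\det}'Q^k_\g$ is the leading Taylor coefficient of $D_\g^k$ at zero.
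\item Let $A\in\mc A$ be invertible, classical and elliptic of order one, with a scalar principal symbol of nonnegative real part. Then $\ell(A^*A)=\ell(AA^*)=2\ell(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\partial_u\Tr_wR_z=-\Tr_w(\dot AR_z^2)=\partial_z\Tr_w(\dot AR_z)$. This is $\mc O(z^{-2})$, and $\Tr_w(\dot AR_z)\to0$. Integrate in $z$.

(ii) In both cases $\Tr(we^{-tA})=\mc O(t^\infty)$, by Theorem~\ref{thm:det} or by locality of the heat kernel. For large $z$ it follows that
\[
\sum w_\alpha\log\det(A_\alpha+z)=-\int_0^\infty e^{-zt}\Tr(we^{-tA})\frac{dt}t ,
\]
where the determinant is $D^k_\g(z)$ or the zeta determinant. This function and its derivative tend to zero as $z\to\infty$. For large $r$ we have $\Tr_wR_z^r=\Tr(wR_z^r)$. So the derivative differs from $\Tr_wR_z$ by a polynomial, which must vanish. By analytic continuation, $\Tr_w(\widehat A+z)^{-1}$ is the weighted sum of the logarithmic derivatives of $(1+1/z)^{\operatorname{rank}\Pi_\alpha}\det(A_\alpha+z)$. Integration gives the claim.

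(iii) By (i), the three quantities have the same derivative along any path of such operators. Join $A$ to $A+\lambda$ by adding complex constants, where $\lambda$ is large. Then join $A+\lambda$ linearly to $\Lambda+\lambda$, and this to $\Lambda$. It remains to show $\ell(\Lambda^2)=2\ell(\Lambda)$. The identity $2y(\Lambda^2+y^2)^{-1}=(y+i\Lambda)^{-1}+(y-i\Lambda)^{-1}$ gives $\ell(\Lambda^2)=\ell(i\Lambda)+\ell(-i\Lambda)$. Finally, $\ell(e^{i\vartheta}\Lambda)$ is constant for $|\vartheta|\leq\pi/2$, by (i) and $\Tr_w1=0$.
\end{proof}

\subsection{Deformation to an Elliptic Operator}
For $\Phi$ and $\Phi^{-1}$ in $\mc A$ as in Section~\ref{sec:gauss}, we put
\[
\mc T(\Phi)=\sum_k(-1)^k\ell(\widehat Q^k)+\sum_\alpha w_\alpha\log\tau(\mc C_\alpha,\bh_\alpha).
\]
By \eqref{eq:cut} this does not depend on the cut. In a smooth family $\frac d{du}\ell(\widehat Q)=\Re\Tr_w(S\dot Q)$, since $\dot\Pi$ is off-diagonal. Lemma~\ref{la:var} and \eqref{eq:ip} give
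\begin{equation}\label{eq:varT}
\frac d{du}\mc T(\Phi)=-\Re\Str_w\big(\Gamma([\bd,\kappa]+\bi\bp)\big)=-\Re\Str_w\Gamma .
\end{equation}

If $\Phi$ and $\Phi^{-1}$ are classical of order zero, then $\Delta=(\bd+\bd^*)^2$ is elliptic. Let $P$ be the orthogonal projector onto its kernel and $\widehat\Delta=\Delta+P$. Following \eqref{eq:RS}, we put
\[
\mc R(\Phi)=\sum_k(-1)^{k+1}\Big(\frac k2\,\ell(\widehat\Delta^k)+\sum_\alpha w_\alpha\log\vol\Phi\bh_\alpha^k\Big).
\]
The variation is computed as in \cite{RS71}. Let $\eta=\bd^*\widehat\Delta^{-1}$, so that $[\bd,\eta]=1-P$. Let $t_k$ be the trace $\Tr_w(\eta\dot\bd)$ in degree $k$. By Lemma~\ref{la:ell}(i), the derivative of $\ell(\widehat\Delta^k)$ is $2\Re(t_k+t_{k-1})$. So the determinants contribute
\[
\Re\Str_w(\eta\dot\bd)=-\Re\Str_w\big(\Gamma(1-P)\big).
\]
The derivative of a harmonic representative $h$ is $\Gamma h$ plus an exact form. So the volumes contribute $-\Re\Str_w(\Gamma P)$. Together,
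\begin{equation}\label{eq:varR}
\frac d{du}\mc R(\Phi)=-\Re\Str_w\Gamma .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
\emph{Step 1.} Let $d_W=Jd|_W$ and $\beta=\Lambda^{-1}d_W^*\in\mc A\cap\Psi^0$. Their principal symbols are $i\xi'\wedge{}$ and $-i|\xi|^{-1}\iota_{\xi'}$. Fix a small $\ve_0>0$. For $0\leq u\leq1$ let $G,j,j',m$ be the operators with parameter $\ve=(1-u)\ve_0$, and put
\[
\Phi_u=(J,\;G+u\beta J),\qquad\text{so that}\qquad\Phi_u^{-1}(a,b)=ja+j'(b-u\beta a).
\]
The lower left block of $\bd$ is now
\[
Q(u)=Q_{2\ve}+u\big(\beta Jdj-Gdj'\beta\big)-u^2\beta Jdj'\beta .
\]
From \eqref{eq:inverse} we compute
\begin{gather*}
Jdj'=-d\theta\wedge m^{-1},\qquad Jdj=d_W+\ve\,d\theta\wedge m^{-1}J\delta_\bbS,\\
-Gdj'=m\,d_Wm^{-1}+\ve J\delta_\bbS\,d\theta\wedge m^{-1}.
\end{gather*}
Up to terms in $\sum\Psi^0Y_i+\Psi^0$, we thus have $Q(u)=Q_{2\ve}+u(\beta d_W+m\,d_Wm^{-1}\beta)$. The operator in parentheses has the principal symbol
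\[
|\xi|^{-1}\sum_{i,l}\xi(X_i)\,\xi(X_l)\big(\delta_{il}+\mc O(\ve)\big).
\]
For small $\ve_0$ the operators $Q(u)$ are therefore of kinetic type, uniformly in $u\in[0,1]$. They depend polynomially on $u$. The diagonal blocks of $\Gamma$ are $0$ and $\dot mm^{-1}$, which commute with local isomorphisms. So $\Str_w\Gamma=0$. By \eqref{eq:varT} and Lemma~\ref{la:ell}(ii),
\begin{equation}\label{eq:step1}
\sum w_\alpha\log T_{2\ve_0}(\bh_\alpha)=\mc T(\Phi_0)=\mc T(\Phi_1).
\end{equation}

\emph{Step 2.} The operator $\Phi_1=(J,-\iota_X+\beta J)$ has order zero. The path $(J,-\iota_X+u\beta J)$ joins it to a unitary bundle map, and along this path $\Gamma$ is off-diagonal. By \eqref{eq:varR} and Lemma~\ref{la:ell}(ii),
\begin{equation}\label{eq:step2}
\sum w_\alpha\log T_\RS(S\M_\alpha,\pi^*F,\bh_\alpha)=\mc R(\Phi_1).
\end{equation}

\emph{Step 3.} It remains to show $\mc R(\Phi_1)=\mc T(\Phi_1)$. The operator $Q=Q(1)$ has order one and the scalar principal symbol
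\[
-i\xi(X)+|\xi'|^2/|\xi| .
\]
It is elliptic. Hence $S$ is classical of order $-1$, and the operator $\bN\in\mc A$ in \eqref{eq:diag} is classical of order zero. Along the path $(1+u\bN)^{-1}\Phi_1$ the operator $\Gamma$ is strictly triangular, so $\mc R$ is constant.

Let $\Pi^o$ be the orthogonal projector onto $\mc V$ and $U_u=1+u(\Pi-\Pi^o)$. Since $(\Pi-\Pi^o)^2=0$, the operator $U_u$ is invertible, and $U_1\Pi U_1^{-1}=\Pi^o$. Composing with $U_u\oplus U_u$ does not change $\mc R$ either, since the two blocks cancel in $\Str_w\Gamma$.

After these two changes the complex is the orthogonal sum of $(\mc C,\partial)$ and of $A=U_1\widehat QU_1^{-1}$ acting between two copies of $\mc V^\perp$. Note that $A=1$ on $\mc V$. The Laplacian in degree $k$ is the orthogonal sum of the Laplacian of $\mc C$ and the restrictions of $(A^k)^*A^k$ and $A^{k-1}(A^{k-1})^*$ to $\mc V^\perp$. By \eqref{eq:RS} and Lemma~\ref{la:ell}(iii),
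\[
\mc R(\Phi_1)=\sum_\alpha w_\alpha\log\tau(\mc C_\alpha,\bh_\alpha)+\sum_k(-1)^{k+1}k\big(\ell(\widehat Q^k)+\ell(\widehat Q^{k-1})\big)=\mc T(\Phi_1).
\]
Together with \eqref{eq:step1} and \eqref{eq:step2} this proves the proposition.
\end{proof}

\subsection{Surgery}
\begin{proposition}\label{prop:surgery}
If $F$ has rank $r$, then $2c(\M,F)=r\,\chi(\M)\,c(S^n,\C)$.
\end{proposition}
\begin{proof}
Let $Y'$ be obtained from a compact $(n+1)$-manifold $Y$ by attaching a handle of index $l$, and let $Y'$ carry a flat bundle of rank $r$. We claim that $c(\partial Y')-c(\partial Y)$ is a number $a_l$ that depends only on $l$, $n$ and $r$.

The manifolds $\partial Y$ and $\partial Y'$ contain tubular neighborhoods $O\cong S^{l-1}\times\R^{n+1-l}$ and $O'\cong\R^l\times S^{n-l}$. The complements of the core spheres in $\partial Y$ and $\partial Y'$ are identified, by a standard map within $O$ and $O'$. Since the handle is contractible, the bundle has compatible parallel trivializations over $O$ and $O'$. Choose metrics $g,h^F$ that agree outside small neighborhoods of the cores and, after shrinking $O$ and $O'$, equal fixed model metrics there. Take a model function $\chi\in C_c^\infty(O)$ that equals one on a larger neighborhood of the core. Define $\chi'\in C_c^\infty(O')$ by $1-\chi'=1-\chi$.

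Do the same for a second pair $Y_0,Y_0'$ with the same $l$ and $r$. Then there are local isomorphisms that carry
\[
1-\chi'\ \text{to}\ 1-\chi,\qquad 1-\chi_0\ \text{to}\ 1-\chi_0',\qquad\chi'\ \text{to}\ \chi_0',\qquad\chi_0\ \text{to}\ \chi .
\]
So the function that equals $1$ on $\partial Y'\sqcup\partial Y_0$ and $-1$ on $\partial Y\sqcup\partial Y_0'$ is balanced. Proposition~\ref{prop:balanced} proves the claim.

Clearly $a_0=r\,c(S^n,\C)$. Attaching a cancelling pair of handles to a ball shows $a_l+a_{l+1}=0$ for $0\leq l\leq n$. A handle decomposition then gives $c(\partial Y)=a_0\chi(Y)$ for every $Y$. Take $Y=\M\times[0,1]$.
\end{proof}

This settles all cases with $\chi(\M)=0$. For the remaining ones we need one example.

\begin{proposition}\label{prop:sphere}
If $n$ is even, then $c(S^n,\C)=0$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:sphere}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
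If $n$ is odd, then $\chi(\M)=0$. If $n$ is even, then $c(S^n,\C)=0$. In both cases Proposition~\ref{prop:surgery} gives $c(\M,F)=0$. The statement for unimodular $F$ follows from \cite{Mul93}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) For an oriented sphere bundle and an acyclic unimodular $F$, the bundle $\pi^*F$ is acyclic and $\tau(S\M,\pi^*F)=\tau(\M,F)^{\chi(S^{n-1})}$. This is the product formula for the torsion of a fibration \cite{Fre92}.

(ii) The formula follows by putting the integral cochain complex in Smith normal form. For a surface as stated, the Gysin sequence shows that the only torsion is $\Z/\chi(\M)\Z$ in degree two.
\end{proof}

\begin{remark}\label{rem:flat}
Let $\M$ be flat and $F$ unitary, and suppose that the pullback of $F$ to a covering torus has no nonzero parallel section. Then $Q_\g$ is invertible for all but countably many $\g$. Indeed, on each Fourier mode $\xi\neq0$ of the torus, $Q_\g$ is an elliptic operator on $S^{n-1}$. By rotation and scaling, its invertibility depends only on $|\xi|/\g$. It is invertible for some value of this ratio, because $\ker Q_\g$ is finite dimensional. By analytic Fredholm theory the exceptional values are discrete.
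\end{remark}

\appendix
\section{\texorpdfstring{Proof of Proposition~\ref{prop:hypo}}{Proof of Proposition 2.3}}\label{app:hypo}
We follow the method of Kohn \cite{Koh73}, which is used for $P_\g$ in \cite{RT22}. The $Y_i$ lie in $\Psi^1$ and have scalar imaginary principal symbols. Hence $Y_i+Y_i^*$ and $[Y_i,A]$ lie in $\Psi^0$ for $A\in\Psi^0$. It follows that $\Lambda^sQ\Lambda^{-s}$ has the form \eqref{eq:type} with other $B_i$. So does $Q^*$, with $-X$ in place of $X$. It therefore suffices to prove a priori estimates in $L^2$.

From \eqref{eq:type} we get, for smooth $f$,
\begin{equation}\label{eq:energy}
\Re\langle Qf,f\rangle\geq\tfrac14\sum\|Y_if\|^2-C\|f\|^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:kohn}
\|f\|_\sigma\lesssim\|(Q+iy)f\|+\|f\|
\end{equation}
for $y=0$, and for all real $y$ if $u=0$. The terms $B_iY_i$ and $B_0$ can be absorbed by \eqref{eq:energy}, so we may assume that they are absent.

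Let $y=0$ and $\mc N=\|Qf\|+\|f\|$. Then $\|Y_if\|\lesssim\mc N$, and also $\|Y_iAf\|\lesssim\mc N$ for $A\in\Psi^0$. Pairing $Qf$ with $Af$ for $A=\Lambda^{-1}\nabla_X$ gives $\|\nabla_Xf\|_{-1/2}\lesssim\mc N$. If $u$ is bounded below, we also have $\|\nabla_{X_l}f\|_{-1/2}\lesssim\mc N$, and so $\|f\|_{1/2}\lesssim\mc N$.

Otherwise $\ve$ is bounded below, and $\|\nabla_Vf\|\lesssim\mc N$ for $V=V_l$. Suppose that a vector field $Z$ satisfies $\|\nabla_Zf\|_{r-1}\lesssim\mc N$ with $0<r\leq1$. Put $H=[\nabla_V,\nabla_Z]$ and $T=\Lambda^{r-2}H\in\Psi^{r-1}$. Then
\[
\|Hf\|^2_{r/2-1}=\langle\nabla_Zf,\nabla_V^*Tf\rangle-\langle\nabla_Vf,\nabla_Z^*Tf\rangle\lesssim\mc N^2 ,
\]
because $\|\nabla_V^*Tf\|_{1-r}\lesssim\|\nabla_Vf\|+\|f\|$ and $\|\nabla_Z^*Tf\|\lesssim\|\nabla_Zf\|_{r-1}+\|f\|$. So $[V,Z]$ satisfies the hypothesis with $r/2$. The fields $V_l$, $X$ and $[V_l,X]$ span $TS\M$, and we obtain $\|f\|_{1/4}\lesssim\mc N$.

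If $u=0$, we apply the same argument to the differential operator $Q+\partial_\vartheta$ on $S\M\times S^1$. The fields $V_l$, $X-\partial_\vartheta$, $[V_l,X]$ and $[V_i,[V_l,X]]$ span the tangent bundle, so we gain $1/8$ of a derivative. Testing on $fe^{iy\vartheta}$ gives \eqref{eq:kohn} for integer $y$, and hence for all real $y$.

For large $\Re z$, \eqref{eq:energy} gives $\Re z\,\|f\|_s\lesssim\|(Q+z)f\|_s$. With \eqref{eq:kohn} this bounds $\|f\|_{s+\sigma}$. At the level $s+\sigma/2$, \eqref{eq:energy} gives
\[
\sum\|Y_if\|_{s+\sigma/2}^2\lesssim\|(Q+z)f\|_s\|f\|_{s+\sigma}+\|f\|^2_{s+\sigma}.
\]
This proves \eqref{eq:hypo} for $f\in H^{s+2}$. The estimate at the level $s-2$ shows that $Q+z$ is injective on $H^s$. The estimates for $Q^*$ and the Hahn--Banach theorem show that $(Q+z)f=f'$ is solvable in $H^s$ for $f'\in H^s$, and in $H^{s+2}$ for $f'\in H^{s+2}$. By density, \eqref{eq:hypo} holds for all solutions. The resolvent is thus compact, and the generalized eigenvectors of $Q$ and $Q^*$ are smooth.

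By \eqref{eq:energy} and the Lumer--Phillips theorem, $e^{-tQ}$ is a strongly continuous semigroup on $H^s$. For $u=0$ and large $r$ and $\lambda$ we have
\[
\frac{t^{r-1}}{(r-1)!}e^{-tQ}=\frac1{2\pi i}\int_{\Re z=\lambda}e^{tz}(Q+z)^{-r}\,dz .
\]
The resolvent $(Q+z)^{-1}=z^{-1}(1-Q(Q+z)^{-1})$ is $\mc O(|z|^{-1})$ as a map $H^s\to H^{s-2}$. We use this bound for two factors and \eqref{eq:hypo} for the others. Then $t^{r-1}e^{-tQ}$ gains $(r-2)\sigma-4$ derivatives, uniformly for $t\leq1$. \qed

\section{\texorpdfstring{Proof of Proposition~\ref{prop:sphere}}{Proof of Proposition 4.6}}\label{app:sphere}
Let $\M$ be the round unit sphere and $F=\C$, so that $S\M=SO(n+1)/SO(n-1)$. The Casimir element acts on $\Omega$ and on $W$ as a nonnegative self-adjoint operator $\Box$ with principal symbol $|\xi|^2$. It commutes with $d$, $\Phi$, $Q=Q_\g$ and the Hodge Laplacian $\Delta$. For $A=Q^k$ or $A=\Delta^k$, let $(\mu_j,a_j)$ be the joint eigenvalues of $\Box$ and $A$, and put
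\[
L_A(t)=\sum_{a_j\neq0}e^{-t\mu_j}\log|a_j| .
\]
Each eigenspace of $\Box$ is a finite dimensional complex, and the cohomology lies in $\ker\Box$. On each eigenspace $\Phi$ is the product of a unitary and a unipotent map. We compute the torsion of the eigenspace once by \eqref{eq:diag} and once by \eqref{eq:RS}, and we sum with the weights $e^{-t\mu}$. This gives
\[
\sum_k(-1)^kL_{Q^k}(t)+\log\tau(\mc C,\bh)+o(1)=\sum_k(-1)^{k+1}\Big(\frac k2L_{\Delta^k}(t)+\log\vol\bh^k\Big)
\]
as $t\to0$. We say that a function has \emph{constant term} $c$ if it is $c+o(1)$ plus a finite linear combination of $t^{-\alpha}$ and $t^{-\alpha}\log t$ with $\alpha>0$. It suffices to show that $L_A$ has constant term $\log|{\det}'A|$.

Put $\Theta(t,s)=\Tr e^{-t\Box-sA}$. For a function $\phi(t,s)$ write
\[
I_\phi(t)=\int_0^1\big(\phi(t,s)-\phi(t,0)\big)\frac{ds}s .
\]
Let $c_A=\sum_{a_j\neq0}\log|E(a_j)|+c_E\,\#\{j\mid a_j=0\}$. By \eqref{eq:E}, and by \eqref{eq:product} or the definition of the zeta determinant,
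\begin{align*}
L_A(t)&=c_A-c_E\Theta(t,0)-\Re I_\Theta(t)+o(1),\\
\log|{\det}'A|&=c_A-\Re\,\mathrm{f.p.}\!\int_0^1\Theta(0,s)\frac{ds}s ,
\end{align*}
where f.p.\ denotes the finite part. Since $S\M$ has odd dimension, $\Theta(t,0)$ has constant term zero. It remains to show that $I_\Theta$ has constant term $\mathrm{f.p.}\int_0^1\Theta(0,s)\,ds/s$.

In both cases we write $\Theta$ as a finite sum of explicit terms $\phi$ and a remainder $\rho$. The remainder will satisfy $\rho(t,s)=\mc O(t+s)$ and $\rho(t,s)\to\rho(0,s)$ for $s>0$. It will also satisfy $\partial_s\rho=\mc O(t^{-K})$ for some $K$, as this holds for $\Theta$ and for the explicit terms. Splitting the integral at $s=t^{K+1}$ and $s=t$ then shows that $I_\rho(t)\to\int_0^1\rho(0,s)\,ds/s$.

\emph{The case $A=\Delta$.} The operators $(t\Box+s\Delta)/(t+s)$ form a compact smooth family of Laplace type. Their heat expansion gives terms $\phi$ that are smooth away from the origin and homogeneous of degrees $\alpha\in\frac12+\Z$. We have
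\[
I_\phi(t)=t^\alpha\int_0^{1/t}\big(\phi(1,x)-\phi(1,0)\big)\frac{dx}x,\qquad\phi(1,x)\sim\sum_{l\geq0}c_lx^{\alpha-l}\quad(x\to\infty).
\]
So the constant term of $I_\phi$ is $c_0/\alpha=\mathrm{f.p.}\int_0^1\phi(0,s)\,ds/s$, as required.

\emph{The case $A=Q$.} We show that the explicit terms can be taken to be multiples of
\begin{equation}\label{eq:terms}
\phi(t,s)=t^as^b(t+\ve s)^{-q}e^{-s^2/(4t)},\qquad a\in\Z,\quad b\in\Z_{\geq0},\quad q\in\tfrac12+\Z,
\end{equation}
so that $\rho(0,s)=\Theta(0,s)$.

Let first $s\geq t^{2/5}$. The terms \eqref{eq:terms} are then $\mc O(t^\infty)$. Write $\Theta$ as the integral of the product of the kernels of $e^{-sQ}$ and $e^{-t\Box}$. Pairs whose base points have distance at most $s/8$ contribute $\mc O(s^\infty)$, by Lemma~\ref{la:return}. The other pairs contribute $\mc O(s^{-K}e^{-cs^2/t})=\mc O(s^\infty)$, by the Gaussian bound for $e^{-t\Box}$. So $\rho=\mc O(t+s)$ in this range.

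For $s\leq t^{2/5}$ we construct a parametrix for $e^{-r(t\Box+sQ)}$, $0\leq r\leq1$. We use coordinates $y$ adapted to the fibration. Put $h=t^{1/10}$ and $\zeta^2=t|\xi|^2+s|\xi_V|^2$. Let $p$ be the full symbol of $t\Box+sQ$, and let
\[
p_0=t|\xi|^2+s\big(\ve|\xi_V|^2+\ve^2\nu(\xi_V)-i\xi(X)\big).
\]
By Lemma~\ref{la:structure} and $s\leq h^4$, the symbols $p-p_0$ and $\partial_\xi p$ are $\mc O(h^2(1+\zeta))$, and $\partial^2_\xi p=\mc O(h^4)$. The drift term $s\,\xi(X)$ is $\mc O(h^{-1}\zeta)$. The same bounds hold for all $y$-derivatives. Define
\begin{gather*}
\mc Ev=(p-p_0)v+\sum_{1\leq|\alpha|\leq2}\frac1{\alpha!}\,\partial_\xi^\alpha p\,D_y^\alpha v,\\
v_0=e^{-rp_0},\qquad v_{l+1}(r)=-\int_0^re^{-(r-r')p_0}\,\mc Ev_l(r')\,dr' .
\end{gather*}
Since $\nu$ is nilpotent, $v_l$ is the product of a polynomial in $(r,t,s,\xi)$ and the Gaussian
\begin{equation}\label{eq:gaussian}
\exp\Big(-r\big(t|\xi_H|^2+(t+\ve s)|\xi_V|^2-is\,\xi(X)\big)\Big).
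\end{equation}
By induction, $|\partial_y^\alpha v_l|\leq Ch^{l-|\alpha|}r^{l/2}e^{-cr\zeta^2}$, with $C,c>0$ depending on $l$ and $\alpha$. The sum $v_0+\dots+v_L$ solves the evolution equation up to the error $\mc Ev_L$, and
\[
|\partial^\alpha_y\mc Ev_L|\leq Ch^{L+1-|\alpha|}(1+\zeta)^{1-L}.
\]
Since $1+\zeta\geq t^{1/2}(1+|\xi|)$, the kernel of the error is $\mc O(t)$ in any given $C^N$ norm once $L$ is large, uniformly in $r$. Patching the charts adds errors supported off the diagonal. These are $\mc O(t^\infty)$, because the Fourier transform of \eqref{eq:gaussian} is a Gaussian with mean $\mc O(rs)$ and covariance $\mc O(r(t+s))$.

The true semigroup is bounded on $L^2$. By Duhamel's formula, $\Theta(t,s)$ therefore equals the trace of the parametrix at $r=1$, up to $\mc O(t)$. In this trace we integrate polynomials against \eqref{eq:gaussian} over $\xi_H\in\R^n$ and $\xi_V\in\R^{n-1}$. The field $X$ is horizontal of length one, so we obtain
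\[
t^{-n/2}(t+\ve s)^{-(n-1)/2}e^{-s^2/(4t)}
\]
times a polynomial in $s$, $t^{\pm1}$ and $(t+\ve s)^{-1}$. As $n$ is even, this is a finite sum of multiples of terms \eqref{eq:terms}.

Finally we check that $I_\phi$ has constant term zero for each term \eqref{eq:terms}. Split the integral at $s=t^{3/4}$. For $s\leq t^{3/4}$, expand the exponential in powers of $s^2/t\leq t^{1/2}$ and substitute $s=tx$. We get terms
\[
t^\alpha\int_0^{t^{-1/4}}x^{b'}(1+\ve x)^{-q}\,\frac{dx}x,\qquad\alpha\in\tfrac12+\Z,\quad b'\in\Z_{\geq0},
\]
where the value at $x=0$ is subtracted if $b'=0$. For $s\geq t^{3/4}$, expand $(t+\ve s)^{-q}$ in powers of $t/s\leq t^{1/4}$ and substitute $s=t^{1/2}x$. We get terms
\[
t^{a'+q'/2}\int_{t^{1/4}}^\infty x^{q'}e^{-x^2/4}\,\frac{dx}x,\qquad a'\in\Z,\quad q'\in\tfrac12+\Z,
\]
and a multiple of $\phi(t,0)\log t$. Each of these integrals has an expansion consisting of a constant, possibly a logarithm, and powers of $t^{1/4}$ with exponents in $\frac12+\Z$. Hence every exponent of $t$ in the expansion of $I_\phi$ is an odd multiple of $\frac12$, $\frac14$ or $\frac18$. None of them is zero. \qed

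\end{document}
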